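\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[OT2,T1]{fontenc}
\usepackage{hyperref}

\DeclareSymbolFont{cyrletters}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyrletters}{"58}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{thmABC}{Theorem}
\renewcommand{\thethmABC}{\Alph{thmABC}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{convention}[theorem]{Convention}
\numberwithin{equation}{section}

\newcommand{\cE}{\mathscr E}
\newcommand{\cF}{\mathscr F}
\newcommand{\cG}{\mathscr G}
\newcommand{\cH}{\mathscr H}
\newcommand{\cN}{\mathscr N}
\newcommand{\cO}{\mathcal O}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bA}{\mathbb A}
\newcommand{\bP}{\mathbb P}
\newcommand{\KC}{\mathit{KC}}
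\newcommand{\KH}{\mathit{KH}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\sm}{\smallsetminus}
\newcommand{\lang}{\longrightarrow}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\res}{res}

\begin{document}

\title{\bf Poitou-Tate duality for Kato complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent
Let $M$ be a finite Galois module over a global field $k$, of order prime to the characteristic. The theorem of Poitou and Tate gives the exact sequence
\begin{equation}\label{classical}
0\to \Sha^1(k,M^\vee)^\vee\to H^2(k,M(1))\to\bigoplus_v H^2(k_v,M(1))\to H^0(k,M^\vee)^\vee\to 0,
\end{equation}
see \cite[(8.6.7), (8.6.10)]{NSW}. It has been carried to higher dimensions in two ways. S.~Saito \cite{Sa} and Geisser and Schmidt \cite{GS} allow any locally constant sheaf of coefficients. Their duality concerns the \'etale cohomology of a fixed scheme, and it does not say which elements of the Shafarevich-Tate groups survive in the function field. Kato's cohomological Hasse principle \cite{Ka} concerns the function field and all other residue fields, but it only generalizes the case $M=\Z/m\Z$. We prove the cohomological Hasse principle for all locally constant coefficients, and determine its defect.

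\medskip
Let $k$ be a global or finite field and $m\ge 1$ an integer invertible in $k$. Let $X$ be a smooth, projective, connected variety over $k$, and $\cF$ a locally constant, constructible sheaf of $\Z/m\Z$-modules on $X$. The \emph{Kato complex} $\KC(X,\cF)$ has in degree $a$ the term
\[
\bigoplus_{x\in X_{(a)}}H^{a+2}(k(x),\cF(a+1))\quad(k\text{ global}),\qquad
\bigoplus_{x\in X_{(a)}}H^{a+1}(k(x),\cF(a))\quad(k\text{ finite}),
\]
where $X_{(a)}$ is the set of points of dimension $a$. The differentials are the residue maps, and the homology is written $\KH_a(X,\cF)$. If $k$ is global, the first formula also defines the Kato complex of the base change $X_v$ of $X$ to the henselization of $k$ at a place~$v$. Let
\[
\Sha^1_\pt(X,\cF^\vee)\subset H^1(X,\cF^\vee)
\]
be the group of classes that vanish at all closed points of all $X_v$ if $k$ is global, and at all closed points of $X$ if $k$ is finite. This group is finite, and it can be computed in the cohomology of the monodromy group of $\cF$ (Lemma~\ref{monodromy}).

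\begin{thmABC}[Poitou-Tate sequence over global fields]\label{thmA}
Let $k$ be a global field. Then the localization map
\[
\lambda_a:\KH_a(X,\cF)\lang\bigoplus_v\KH_a(X_v,\cF)
\]
is an isomorphism for $a\ge 2$, and there is an exact sequence
\begin{multline*}
0\to\KH_1(X,\cF)\xrightarrow{\lambda_1}\bigoplus_v\KH_1(X_v,\cF)\to\Sha^1_\pt(X,\cF^\vee)^\vee\\
\to\KH_0(X,\cF)\xrightarrow{\lambda_0}\bigoplus_v\KH_0(X_v,\cF)\to H^0(X,\cF^\vee)^\vee\to0.
\end{multline*}
\end{thmABC}

\begin{thmABC}[Poitou-Tate duality over finite fields]\label{thmB}
Let $k$ be a finite field. Then $\KH_a(X,\cF)=0$ for $a\ge2$, and
\[
\KH_1(X,\cF)\cong\Sha^1_\pt(X,\cF^\vee)^\vee,\qquad \KH_0(X,\cF)\cong H^0(X,\cF^\vee)^\vee.
\]
\end{thmABC}

For $X=\Spec k$, Theorem~\ref{thmA} is the sequence \eqref{classical}. It makes no assumption on the reduction of $X$ or $\cF$ at any place, and real places are allowed. If $X$ has dimension $d\ge1$ and function field $K$, it shows that a class in $H^{d+2}(K,\cF(d+1))$ is zero as soon as it is unramified on $X$ and trivial at every place of $k$. Here the residues cannot be ignored, as the classes $(t)\cup\alpha$ over $k(t)$ with $\alpha\in\Sha^2(k,M(1))$ show. One consequence is a Hasse norm theorem in Milnor $K$-theory which, unlike the classical one, needs no cyclicity assumption (Corollary~\ref{norms}).

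For $\cF=\Z/m\Z$ the group $\Sha^1_\pt$ vanishes, and the two theorems become conjectures of Kato, proved by Jannsen \cite[Thms.~0.5, 0.6]{Ja} and by Kerz and Saito \cite{KS}. These authors first treat the coefficients $\mathbb Q_\ell/\Z_\ell$ by Deligne's theory of weights, and then pass to finite coefficients by the norm residue isomorphism. Their results extend to permutation sheaves by Shapiro's lemma. A general $\cF$ need not lift to characteristic zero, and d\'evissage is obstructed because $\KC(X,\cF)$ is not exact in $\cF$. In fact Kato's statement is false for general $\cF$. For example, let $k$ be finite of odd characteristic, let $\Gamma=(\Z/2\Z)^2$ be a quotient of $\pi_1(X)$, and let $\cF^\vee$ be the augmentation ideal of $\Z/4\Z[\Gamma]$. Then $\KH_1(X,\cF)$ has order two.

Our proofs of Theorems~\ref{thmA} and~\ref{thmB} use neither weights nor the norm residue isomorphism, so they are new for constant coefficients too. The main point is Proposition~\ref{key}. It identifies the part of the top Shafarevich-Tate group of a suitable affine variety that survives in the function field. To prove it we dualize and remove a moving hypersurface. By the theorems of Hilbert and Chebotarev, a locally trivial class of degree one for a general hypersurface is inflated from the monodromy group of the whole family. It is then trivial on the inertia groups of the family, and this forces it to come from finitely many points of the boundary. The reduction to normal crossings by alterations and pull-back maps is taken from \cite{KS}, and the induction in Section~\ref{proofs} is modelled on \cite{JS} and \cite{KS}.

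We use in an essential way that $m$ is invertible and that $\cF$ is locally constant on all of $X$. Nothing is claimed for ramified coefficients.

\section{Notation and conventions}

The following notation is fixed throughout.

\begin{itemize}
\item $k$ is a global or finite field, $\bar k$ an algebraic closure, $G_k$ the absolute Galois group, and $\bar V=V\otimes_k\bar k$.
\item $k_v$ is from now on the henselization of $k$ at $v$. For archimedean $v$ this means the algebraic closure of $k$ in the completion.
\item $m$ is a power of a prime $\ell$ invertible in $k$. This is no loss of generality.
\item Cohomology is \'etale cohomology. A lisse sheaf is a locally constant, constructible sheaf of $\Z/m\Z$-modules, and $(-)^\vee=\Hom(-,\Z/m\Z)$.
\item $\cF$ is a lisse sheaf and $\cG=\cF^\vee$. The same letters denote their pull-backs.
\item $N(V)=H^a(\bar V,\cF(a))$, if $V$ is a smooth affine variety of pure dimension $a$ or the spectrum of a function field in $a$ variables over $k$. In the first case $N(V)$ is a finite $G_k$-module, and $N(V)^\vee=H^a_c(\bar V,\cG)$.
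\item A \emph{log pair} $(X,Y)$ is a smooth, projective, connected variety $X$ with a divisor $Y=Y_1\cup\dots\cup Y_n$ that has simple normal crossings over $k$. Its \emph{strata} are the connected components of the intersections $Y_J=\bigcap_{j\in J}Y_j$, including $Y_\varnothing=X$. The strata of dimension zero are the \emph{corners}.
\item A smooth divisor $H\subset X$ is \emph{transversal} if $Y+H$ has simple normal crossings over $k$.
\end{itemize}

\begin{convention}\label{changek}
If a variety is defined over a finite extension $k'$ of $k$, then by Shapiro's lemma the groups studied below are the same whether we regard it over $k$ or over $k'$. They are also unchanged by a finite, purely inseparable base extension. Thus we may always assume that finitely many given closed points are separable over $k$, and that the normalization of a given curve is smooth.
\end{convention}

\begin{convention}
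Let $k$ be global. A statement holds for \emph{general small} $b$ if it holds for all $b\in k^\times$ that lie in some separable Hilbert subset of $k$ and are close enough to $0$ at some finite set of nonarchimedean places. Separable Hilbert subsets satisfy weak approximation \cite[Lemma~3.4]{Ge}, cf.\ \cite[\S13.3]{FJ}. Hence finitely many such statements hold simultaneously for infinitely many $b$.
\end{convention}

We will often use the following consequence of Chebotarev's theorem. Let $E$ be a finite $G_k$-module, and $\Pi$ a finite quotient of $G_k$ through which the action factors. Then every class in $\Sha^1(k,E)$ is inflated from a class in $H^1(\Pi,E)$ that vanishes on all cyclic subgroups of $\Pi$.

\section{Kato complexes}

For a discrete $\Z/m\Z[G_k]$-module $N$ we put
\[
T_0(N)=N_{G_k},\qquad T_1(N)=\Sha^2(k,N(1)).
\]
The index $1$ is used only if $k$ is global. Both functors are additive and commute with filtered direct limits. For finite $N$ we have natural isomorphisms
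\begin{equation}\label{dual}
T_0(N)^\vee\cong H^0(k,N^\vee),\qquad T_1(N)^\vee\cong\Sha^1(k,N^\vee).
\end{equation}
For $N=N(V)$ with $V$ smooth and affine of dimension $a$, the second one is the duality of \cite{Sa} and \cite[Thm.~A]{GS} in degree $a+2$.

\begin{definition}
Let $Z$ be a variety over $k$ with a lisse sheaf $\cF$. We denote by $R^i(Z)$ the complex with terms
\[
R^i_a(Z)=\bigoplus_{x\in Z_{(a)}}T_i(N(x))
\]
and with the differential $\partial$ induced by the residue maps on $\bar Z$.
\end{definition}

These complexes are covariant for proper morphisms. A closed subset $Z'\subset Z$ gives an exact localization sequence $0\to R^i(Z')\to R^i(Z)\to R^i(Z\sm Z')\to0$.

\begin{lemma}\label{rows}
If $k$ is finite, then $\KC(Z,\cF)\cong R^0(Z)$. If $k$ is global, there is an exact sequence of complexes
\[
0\to R^1(Z)\to\KC(Z,\cF)\to\bigoplus_v\KC(Z_v,\cF)\to R^0(Z)\to0.
\]
\end{lemma}

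\begin{proof}
For finite $k$ and $x\in Z_{(a)}$, the Hochschild-Serre spectral sequence gives $H^{a+1}(k(x),\cF(a))=H^1(k,N(x))=T_0(N(x))$. For global $k$, \cite[Prop.~1.2, Rem.~1.4\,(a)]{Ja} applies to arbitrary $\ell$-primary Galois modules, also in the presence of real places. It states that the edge maps identify the kernel and cokernel of
\[
H^{a+2}(k(x),\cF(a+1))\lang\bigoplus_vH^{a+2}(k(x)\otimes_kk_v,\cF(a+1))
\]
with those of $H^2(k,N(x)(1))\to\bigoplus_vH^2(k_v,N(x)(1))$. These are $T_1(N(x))$ and $T_0(N(x))$. The edge maps commute with residues, up to signs that depend only on~$a$.
\end{proof}

\begin{lemma}\label{pullback}
Let $f:X'\to X$ be a proper morphism of integral varieties, generically finite of degree $\delta$, with $X$ smooth. There are maps $f^*:H_a(R^i(X))\to H_a(R^i(X'))$ with $f_*f^*=\delta$. They commute with restriction to open subsets of $X$, and for $a=\dim X$ they are induced by the extension of function fields.
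\end{lemma}

\begin{proof}
As in \cite[\S4]{KS} we use the intersection theory of Rost \cite{Ro}. Let $k^s$ be the separable closure of $k$. For fields $E$ over $X$, the groups $\bigoplus_qH^q(E\otimes_kk^s,\cF(q))$ form a cycle module over $X$ with $G_k$-equivariant structure maps. Applying $T_i$ gives a cycle module again. Indeed, all axioms but the one on finite support are identities between additive maps. That axiom persists because an element of $T_i(N)$ comes from a finite submodule of $N$. The complex $R^i(Z)$ is one of the associated cycle complexes.

Now define $f^*$ as in \cite[\S12]{Ro}. It is the flat pull-back along $X'\times X\to X$, followed by specialization to the normal bundle of the graph of $f$ \cite[\S11]{Ro}, followed by the inverse of the homotopy isomorphism \cite[8.6]{Ro}. Every scheme in this construction is an $X$-scheme through the second projection, so a cycle module over $X$ suffices. The construction commutes with restriction to open subsets, and gives the flat pull-back where $f$ is flat \cite[12.2]{Ro}. The push-forward along $X'\times X\to X\times X$ takes the first map to $\delta$ times the flat pull-back along $X\times X\to X$, and it commutes with the other two maps. Hence $f_*f^*=\delta\cdot\mathrm{id}^*=\delta$.
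\end{proof}

\section{Pencils}

In this section $(X,Y)$ is a log pair of dimension $d\ge1$, $\cF$ is lisse on $X$, and $U=X\sm Y$. We put
\[
Q=\bigoplus_{x\text{ corner}}N(x).
\]
If $H$ is an ample divisor containing no corner, then the iterated residues, taken in the order in which the $Y_j$ are numbered, define a map of finite $G_k$-modules
\[
\res:N(U\sm H)\lang Q.
\]
We write $\iota:Q^\vee\to H^d_c(\bar U\sm\bar H,\cG)$ for its dual.

Let $s_0,s_\infty$ be sections of an ample line bundle on $X$. Put $Z_t=\{s_0=ts_\infty\}$, $Z_\infty=\{s_\infty=0\}$ and $B=Z_0\cap Z_\infty$.

\begin{definition}
The pencil $(Z_t)$ is \emph{admissible} if $Z_\infty$ is transversal and $Y+Z_0+Z_\infty$ has simple normal crossings, with $Z_0$ smooth, in a neighbourhood of $Z_\infty$. It is \emph{centred} if moreover $Z_0$ contains every corner and meets the one-dimensional strata transversally there.
\end{definition}

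For an admissible pencil we have the morphism
\[
f=s_0/s_\infty:U\sm B\lang\bP^1
\]
with affine fibres. All but finitely many $Z_t$ are transversal, because $Z_\infty$ is. No $Z_t$ contains a stratum $S$ of positive dimension, since otherwise $B\cap S$ would be a nonempty divisor on $S$.

\begin{lemma}\label{exist}
Let $k$ be infinite, and let $P$ be a finite set of separable closed points of $X$ that are not corners. There is a centred pencil such that every $x\in P$ lies on $Z_0\sm B$, and $Z_0$ meets the smallest stratum containing $x$ transversally at $x$.
\end{lemma}

\begin{proof}
Let $C$ be the reduced union of $P$ and the corners. Choose a very ample line bundle $L$ such that the sections of $L\otimes\mathcal I_C$ generate this sheaf and embed $X\sm C$. By Bertini's theorem we can take a general section $s_\infty$ of $L$, and then a general section $s_0$ of $L\otimes\mathcal I_C$.
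\end{proof}

\begin{lemma}\label{fibres}
Consider an admissible pencil and a point $s\in\bP^1(\bar k)$. Let $W_s$ be the base change of $f$ to the strict henselization of\/ $\bP^1$ at $s$. Then $H^q(W_s,\cF)=0$ for $q>d$, and the iterated residues give an isomorphism
\[
H^d(W_s,\cF(d))\cong\bigoplus_x\cF_x,
\]
where $x$ runs through the geometric corners on $Z_s$.
\end{lemma}

\begin{proof}
We work over $\bar k$ and write $(-)_{(s)}$ for the base change. For a stratum $S$, let $\tilde S\subset S\times\bP^1$ be the incidence variety of the pencil. It contains $S\sm B$ as the complement of $(B\cap S)\times\bP^1$. Along this divisor we have a smooth pair over $\bP^1$. Relative purity \cite[XVI, 3.7]{SGA4} and proper base change therefore give
\[
H^a((S\sm B)_{(s)},\cF)=H^a((S\cap Z_s)\sm B,\cF).
\]
If $\dim S>0$, the variety on the right is affine of dimension less than $\dim S$. So the group vanishes for $a\ge\dim S$ by the affine Lefschetz theorem \cite[XIV, 3.2]{SGA4}.

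Let $j:U\to X$ be the inclusion. As $\cF$ is lisse on $X$, the sheaf $R^bj_*\cF$ is the sum of the sheaves $\cF(-b)|_S$ over the strata of codimension $b$. In the Leray spectral sequence for $W_s\subset(X\sm B)_{(s)}$, the only term of total degree at least $d$ is therefore $E_2^{0,d}$, the contribution of the corners.
\end{proof}

Let $\pi:W\to\bA^1$ be the family with fibres $U\sm Z_t$, and put $\cH=R^d\pi_!\cG$. Its stalks are the modules $N(U\sm Z_t)^\vee$. If the pencil is centred, then $\iota$ is a map of sheaves $Q^\vee\to\cH$ on $\bA^1\sm\{0\}$.

\begin{lemma}\label{split}
Consider a centred pencil, and let $\eta$ be the generic point of the henselization of\/ $\bA^1_k$ at $0$.
\begin{enumerate}
\item[\rm(i)] The map $\iota:Q^\vee\to\cH$ has a retraction over $\eta$.
\item[\rm(ii)] Let $k$ be global and $v$ a nonarchimedean place. If $b\in k^\times$ is close enough to $0$ at $v$, then $\iota:Q^\vee\to N(U\sm Z_b)^\vee$ has a $G_{k_v}$-equivariant retraction.
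\end{enumerate}
\end{lemma}

\begin{proof}
(i) On $X\times\bA^1$ let $D_0$ be the divisor $s_0=ts_\infty$, and put $D_j=Y_j\times\bA^1$ for $j\ge1$. The extension by zero $\cG_!$ of $\cG|_W$ has the resolution
\[
\cG\to\bigoplus_{|J|=1}\cG|_{D_J}\to\bigoplus_{|J|=2}\cG|_{D_J}\to\cdots,\qquad J\subset\{0,\dots,n\}.
\]
A geometric corner $x$ lies on $Y_j$ for $j$ in a set $J_x$ of $d$ indices. Over $t\ne0$ the summand $\cG_x$ of $\cG|_{D_{J_x}}$ is a subcomplex in degree $d$. Up to sign, its inclusion induces the $x$-component of $\iota$.

We compute the nearby cycles of $\cG_!$ at $(x,0)$. Only the subsets $J$ of $J_x\cup\{0\}$ contribute. For a proper subset, $D_J$ is smooth over $\bA^1$ at $(x,0)$, because the pencil is centred. It therefore contributes $\cG_x$. For the full set, $D_J$ has empty generic fibre near $(x,0)$ and contributes nothing. So $(R\Psi\cG_!)_x$ is obtained from the exact complex $\bigoplus_{J\subset J_x\cup\{0\}}\cG_x$ by deleting its last term. Its cohomology is concentrated in degree $d$, and each summand with $|J|=d$ maps isomorphically onto it. It follows that the composite
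\[
Q^\vee\xrightarrow{\ \iota\ }\cH_{\bar\eta}=H^d(\bar X,R\Psi\cG_!)\lang\bigoplus_x(R^d\Psi\cG_!)_x
\]
is an isomorphism. Both maps are $\Gal(\bar\eta/\eta)$-equivariant, which proves (i).

(ii) The sheaves are constructible. So the retraction is defined on $T\sm\{0\}$ for some \'etale neighbourhood $(T,0)$ of $0\in\bA^1$ with $0\in T(k)$. By Hensel's lemma, every nonzero $b$ close enough to $0$ lifts to a $k_v$-point of $T\sm\{0\}$.
\end{proof}

\section{Shafarevich-Tate groups at the generic point}

We begin with a statement on the projective line. Let $V\subsetneq\bP^1_k$ be a dense open subscheme and $\cN$ a lisse sheaf on $V$. Let $I_s$ be the geometric inertia group at a point $s\in\bP^1(\bar k)\sm\bar V$. For $b\in V(k)$ we have the boundary map
\[
\beta:D=\bigoplus_s\cN^{I_s}\lang E_b=H^1_c(\bar V\sm\{b\},\cN).
\]
We let $b$ vary. The resulting sheaf is a variant of a construction used by Nori \cite{No}.

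\begin{lemma}\label{curve}
Let $k$ be global. There are a finite Galois extension $k_1/k$ splitting $D$ and a separable Hilbert subset of\/ $V(k)$ such that, for $b$ in this subset,
\[
H^0(k,E_b)=\beta\,H^0(k,D),\qquad \Sha^1(k,E_b)\subset\beta\,H^1(k_1/k,D).
\]
\end{lemma}

\begin{proof}
The groups $H^1_c(\bar V\sm\{t\},\cN)$ are the stalks of a sheaf $\cE$ on $V$, the first direct image with compact support from the complement of the diagonal in $V\times V$. With $A=H^1_c(\bar V,\cN)$ we have an exact sequence
\begin{equation}\label{ext}
0\to\cN\to\cE\to A\to0.
\end{equation}
In particular $\cE$ is lisse. Let $N$ and $E$ be the stalks of $\cN$ and $\cE$ at a geometric point, and put $\Delta=\pi_1(\bar V)$.

An element $a\in A$ is the class of an $\cN$-torsor on $\bar V$ with trivializations on the punctured henselizations at the points $s$. A lift of $a$ to $\cE_t$ is a trivialization at $t$. So the preimage of $a$ in $\cE$ is this torsor itself. Hence the connecting map of \eqref{ext} is, up to sign, the map $A\to H^1(\Delta,N)$ in the exact sequence
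\begin{equation}\label{supports}
0\to N^\Delta\to D\to A\to H^1(\Delta,N)\to\bigoplus_sH^1(I_s,N).
\end{equation}

We draw two conclusions. First, $\#E^\Delta=\#N^\Delta\cdot\#(D/N^\Delta)=\#D$. The map $\beta:D\to E^\Delta$ is injective, because a section of $\cN$ that vanishes at a point is zero. Thus
\begin{equation}\label{invariants}
\beta:D\cong E^\Delta.
\end{equation}
Second, the map
\begin{equation}\label{inj}
H^1(\Delta,E)\lang\Hom(\Delta,A)\oplus\bigoplus_sH^1(I_s,E)
\end{equation}
is injective. Indeed, a class in the kernel comes from some $y\in H^1(\Delta,N)$. The connecting maps $A\to H^1(I_s,N)$ vanish, so $H^1(I_s,N)$ injects into $H^1(I_s,E)$. Hence $y$ is trivial on every $I_s$. By \eqref{supports} it comes from $A$, and so it dies in $H^1(\Delta,E)$.

Let $\Pi$ and $\Delta_0$ be the images of $\pi_1(V)$ and $\Delta$ in $\Aut(E)$, and write $\Pi/\Delta_0=\Gal(k_1/k)$. We take the points $b$ for which $b_*:G_k\to\Pi$ is surjective. The first assertion now follows from \eqref{invariants}.

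A class in $\Sha^1(k,E_b)$ is inflated from some $c\in H^1(\Pi,E)$ that vanishes on all cyclic subgroups. The image of $c$ in $\Hom(\Delta,A)$ is therefore zero. Since $\ell$ is invertible in $k$, the image of $I_s$ in $\Pi$ has cyclic $\ell$-Sylow subgroups, so $c$ vanishes on $I_s$ too. By \eqref{inj}, $c$ vanishes on $\Delta$, hence on $\Delta_0$. So $c$ comes from $H^1(\Pi/\Delta_0,E^{\Delta})=\beta\,H^1(k_1/k,D)$.
\end{proof}

\begin{proposition}\label{key}
Let $k$ be global and $(X,Y)$ a log pair of dimension $d\ge1$, with function field $K$ and a centred pencil $(Z_t)$. Let $\cF$ be lisse on $X$ and $U=X\sm Y$. For general small $b$, $H=Z_b$ and $i=0,1$, the map
\[
\res:T_i(N(U\sm H))\lang T_i(Q)
\]
is surjective, and its kernel maps to zero in $T_i(N(\Spec K))$.
\end{proposition}

\begin{proof}
\emph{Surjectivity.} Choose a dense open $V_1\subset\bA^1\sm\{0\}$ on which $\cH$ is lisse, and let $\Pi_1$ be the monodromy group of $\cH|_{V_1}$. By Lemma~\ref{split}\,(i), $\iota$ is injective on $V_1$. So $\res:N(U\sm H)\to Q$ is surjective for $b\in V_1(k)$, which settles $i=0$.

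For $i=1$ we assume that $b_*:G_k\to\Pi_1$ is surjective. By \eqref{dual} we must show that a class $c\in\Sha^1(k,Q^\vee)$ with $\iota(c)=0$ vanishes. The class $c$ is inflated from the image of $G_k$ in $\Aut(Q)$, which is a quotient of $\Pi_1$. As inflation is injective, $\iota(c)$ vanishes already over $\Pi_1$, hence in $H^1(\eta,\cH)$. By Lemma~\ref{split}\,(i), $c$ vanishes in $H^1(\eta,Q^\vee)$. Since $\Gal(\bar\eta/\eta)\to G_k$ is surjective, $c=0$.

\emph{The kernel.} Choose a dense open $V\subset V_1$ over which $f$ is smooth and all $R^qf_!\cG$ are lisse. Put $\cN=R^{d-1}f_!\cG|_V$, and $U'=f^{-1}(V\sm\{b\})\subset U\sm H$ for $b\in V(k)$. The fibres are smooth and affine of dimension $d-1$, so $R^qf_!\cG|_V=0$ for $q<d-1$. In the notation of Lemma~\ref{curve}, the Leray spectral sequence gives
\[
N(U')^\vee=H^1_c(\bar V\sm\{b\},\cN)=E_b.
\]
Let $W_s^\circ$ be the generic fibre of $W_s$. By duality on the fibres and for $I_s$, we have $H^d(W_s^\circ,\cF(d))=(\cN^{I_s})^\vee$, and the dual of $\beta$ is the restriction map
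\[
N(U')\lang\bigoplus_sH^d(W_s^\circ,\cF(d))=D^\vee.
\]
The points $s$ are different from $b$. So on $N(U\sm H)$ this map factors through $\bigoplus_sH^d(W_s,\cF(d))$. By Lemma~\ref{fibres} it vanishes on the kernel of $\res$. Dually, the composite $D\to N(U')^\vee\to N(U\sm H)^\vee$ has the form $\iota\circ\varphi$ with a $G_k$-map $\varphi:D\to Q^\vee$.

Take $k_1$ as in Lemma~\ref{curve}, and enlarge it so that it splits $Q$. It does not depend on $b$. Choose a finite set $\Sigma$ of nonarchimedean places at which every decomposition group of $k_1/k$ occurs. This is possible because the archimedean decomposition groups are cyclic. We require that $b$ satisfy Lemma~\ref{curve}, and Lemma~\ref{split}\,(ii) for all $v\in\Sigma$.

Let $c\in\Sha^1(k,N(U\sm H)^\vee)$ be the image of a class in $\Sha^1(k,N(U')^\vee)$. By Lemma~\ref{curve}, $c=\iota(c_0)$ with $c_0\in H^1(k_1/k,Q^\vee)$. For $v\in\Sigma$ the map $\iota$ is split injective over $k_v$, so $c_0$ vanishes at $v$. By the choice of $\Sigma$ it vanishes at all places. Thus the image of $\Sha^1(k,N(U')^\vee)$ lies in $\iota\,\Sha^1(k,Q^\vee)$. By Lemma~\ref{curve} the image of $H^0(k,N(U')^\vee)$ also lies in $\iota\,H^0(k,Q^\vee)$. By \eqref{dual}, the kernel of $\res$ maps to zero in $T_i(N(U'))$ for $i=0,1$.
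\end{proof}

Over a finite field we apply this to the generic member of a pencil.

\begin{proposition}\label{keyfinite}
Let $k$ be finite and $(X,Y)$ a log pair of dimension $d\ge2$, with $U=X\sm Y$ affine and $\cF$ lisse on $X$. If the image of $\alpha\in T_0(N(U))$ in $R^0_d(X)$ is a cycle, then this image is zero.
\end{proposition}

\begin{proof}
By a transfer argument we may replace $k$ by a finite extension of degree prime to $\ell$. So we may assume that there is an admissible pencil. Let $X'$ be its generic member, a variety of dimension $d-1\ge1$ over the global field $k'=k(t)$. Put $Y'=(Y\cup Z_\infty)\cap X'$. Then $(X',Y')$ is a log pair with the same function field as $X$, and $U'=X'\sm Y'$ is the generic fibre of $f$. We regard $\alpha$ as an element of $H^{d+1}(U,\cF(d))$ and restrict it to
\[
\alpha'\in H^{d+1}(U',\cF(d))=H^2(k',N(U')(1)).
\]

Let $s$ be a closed point of $\bP^1_k$, that is, a place of $k'$, and $\bar s$ a geometric point over it. The restriction of $\alpha'$ to $k'_s$ comes from the restriction of $\alpha$ to $(U\sm B)\times_{\bP^1}\Spec\cO^h_s$. By Lemma~\ref{fibres}, the cohomology of this scheme in degree $d+1$ is $H^1(k(s),H^d(W_{\bar s},\cF(d)))$, and it is detected by the iterated residues at the corners on $Z_s$. These vanish on $\alpha$, because $\alpha$ has residue zero at the generic point of each $Y_j$. Hence $\alpha'\in T_1(N(U'))$, where $T_1$ is formed over $k'$.

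The class $\alpha'$ has residue zero along the components of $Y\cap X'$, and it extends over the generic points of $Z_\infty\cap X'$. So its iterated residues at the corners of $(X',Y')$ vanish. By Proposition~\ref{key}, $\alpha'$ dies in the function field.
\end{proof}

\section{Low degrees}

Let $S$ be a smooth, projective, connected variety on which $\cF$ is lisse. We put
\[
\Phi^0(S)=H^0(S,\cG),\qquad\Phi^1(S)=\Sha^1_\pt(S,\cG).
\]
Let $\Gamma_S$ be the monodromy group of $\cG$, a finite quotient of $\pi_1(S)$. A \emph{decomposition group} at a closed point $x\in S$ is a conjugate of the image of $G_{k(x)}$ if $k$ is finite. If $k$ is global, it is a conjugate of the image of $G_{k(x)_w}$ for a nonarchimedean place $w$ of $k(x)$.

\begin{lemma}\label{monodromy}
The group $\Phi^1(S)$ consists of the classes in $H^1(\Gamma_S,\cG)$ that vanish on all decomposition groups. If $k$ is finite, these are the classes that vanish on all cyclic subgroups.
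\end{lemma}

\begin{proof}
In any finite quotient of $\pi_1(S)$, every cyclic subgroup lies in a decomposition group. For finite $k$ this is Chebotarev's theorem \cite[Thm.~7]{Se}. For global $k$, Hilbert's theorem gives a closed point $x$ such that $G_{k(x)}$ surjects onto the quotient, and we apply Chebotarev's theorem to $k(x)$. So a class that vanishes on all decomposition groups vanishes on all procyclic subgroups of $\pi_1(S)$. In particular it is trivial at the archimedean places. It is also trivial on the kernel of $\pi_1(S)\to\Gamma_S$, where it is a homomorphism, so it is inflated from $\Gamma_S$.
\end{proof}

Let $k$ be global. We call a set $P$ of closed points of $S$ \emph{sufficient} if every decomposition group in $\Gamma_S$ is contained in one at a point of $P$. Let $S'\subset S$ be a smooth, connected, closed subvariety with $\Gamma_{S'}=\Gamma_S$. By Lemma~\ref{monodromy},
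\begin{equation}\label{full}
\Phi^i(S)\cong\Phi^i(S')\quad\text{for }i=0,1,
\end{equation}
provided that $k$ is finite, or that $k$ is global and $S'$ contains a sufficient set.

If $\dim S\ge2$ and $S'$ is a smooth ample divisor, then $S'$ is connected and $\Gamma_{S'}=\Gamma_S$. Indeed, the preimage of $S'$ in the $\Gamma_S$-covering of $S$ is ample, hence connected.

\begin{lemma}\label{lefschetz}
Let $k$ be global and $(X,Y)$ a log pair of positive dimension. There is a centred pencil such that, for general small $b$ and every stratum $S$ of positive dimension, $S'=S\cap Z_b$ is smooth and connected and satisfies \eqref{full}.
\end{lemma}

\begin{proof}
Let $L$ be a finite extension of some $k_v$ with $v$ nonarchimedean. The image of $G_L$ in $\Gamma_S$ attached to a point of $S(L)$ is locally constant up to conjugacy, and nonempty open subsets of $S(L)$ are Zariski dense in $S$. Since $\Gamma_S$ has finitely many subgroups, there is a finite sufficient set $P_S\subset S$ that avoids the smaller strata. By Convention~\ref{changek} we can apply Lemma~\ref{exist} to the union of the $P_S$.

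Consider $x\in P_S$ and one of the finitely many places $w$ of $k(x)$ that are needed. The function $s_0/s_\infty$ on $S$ is smooth at $x$ and vanishes there. For small $b$, the variety $S\cap Z_b$ therefore has a $k(x)_w$-point as close to $x$ as we like. So it contains a sufficient set. This finishes the proof if $\dim S\ge2$.

If $S$ is a curve, then $s_0/s_\infty:S\to\bP^1$ is finite and generically \'etale. For $b$ in a separable Hilbert set, the fibre over $b$ of the $\Gamma_S$-covering of $S$ is the spectrum of a separable field extension. Then $S'$ is a single point with $\Gamma_{S'}=\Gamma_S$.
\end{proof}

\begin{proposition}\label{low}
For $i=0,1$ there are isomorphisms
\[
H_i(R^0(S))\cong\Phi^i(S)^\vee\quad(k\text{ finite}),\qquad H_0(R^i(S))\cong\Phi^i(S)^\vee\quad(k\text{ global}),
\]
under which push-forward along a closed immersion is dual to restriction.
\end{proposition}

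\begin{proof}
Let $k$ be finite and $s=\dim S$. The Kato complex is the top row of the coniveau spectral sequence for $\cF(s)$. This gives $\KH_0(S,\cF)=H^{2s+1}(S,\cF(s))$ and an exact sequence
\[
\bigoplus_{x\in S_{(0)}}H^0(x,\cF)\to H^{2s}(S,\cF(s))\to\KH_1(S,\cF)\to0.
\]
The assertion follows by Poincar\'e duality over $k$.

Let $k$ be global. Restriction to closed points and \eqref{dual} define a map $\psi_S:R^i_0(S)\to\Phi^i(S)^\vee$, compatible with push-forward. To see that it kills boundaries we may assume that $S$ is a curve. Let $j:V\to S$ be a dense affine open, and $y\in\Phi^i(S)$. The dual of the residue map of $V$ sends $y|_{S\sm V}$ to a class in $H^i(k,H^1_c(\bar V,\cG))$. This group injects into $H^{i+1}(S,j_!\cG)$, because $H^0_c(\bar V,\cG)=0$. There the class is the boundary of $y|_{S\sm V}$, which is zero because $y$ is defined on $S$. So $\psi_S$ is defined on $H_0(R^i(S))$.

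We prove that $\psi_S$ is bijective by induction on $\dim S$. For a point this is \eqref{dual}. Let $\dim S\ge1$ and $z\in R^i_0(S)$. It suffices to find a smooth connected divisor $S'$ satisfying \eqref{full} such that the class of $z$ comes from $H_0(R^i(S'))$. For then $\psi_S$ is surjective, and $\psi_S(z)=0$ implies that $z$ is a boundary.

If $\dim S\ge2$, we take a smooth ample divisor through the support of $z$ and a finite sufficient set. If $S$ is a curve, let $Y$ be the support of $z$. We choose $S'=Z_b$ for the log pair $(S,Y)$ as in Lemma~\ref{lefschetz} and Proposition~\ref{key}. There is $\tau\in T_i(N(S\sm(Y\cup S')))$ with $\res\tau=z$, and $z-\partial\tau$ is supported on $S'$.
\end{proof}

\section{Proofs of Theorems A and B}\label{proofs}

We put $e=0$ if $k$ is global and $e=1$ if $k$ is finite.

\begin{theorem}\label{acyclic}
Let $X$ be smooth and projective over $k$, and $\cF$ lisse on $X$. Then $H_a(R^i(X))=0$ for $a>e$.
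\end{theorem}

\begin{proof}
We write $H_a(Z)$ for $H_a(R^i(Z))$. We argue by induction on $d=\dim X$, for all $k$ and $\cF$ at once. Let $X$ be connected, and let $\xi\in H_a(X)$ with $e<a\le d$.

\medskip\noindent
\underline{Step 1}. \emph{We may assume that there is a log pair $(X,Y)$ with $U=X\sm Y$ affine, such that $\xi$ comes from $H_a(Y)$ if $a<d$, and from $T_i(N(U))$ if $a=d$.}

\smallskip
There is a closed subset $Z\ne X$ with affine complement such that $\xi$ vanishes on $X\sm Z$ if $a<d$, and comes from $T_i(N(X\sm Z))$ if $a=d$. Gabber's theorem \cite[Exp.~X, Thm.~2.1]{ILO} gives an alteration $X'\to X$ of degree prime to $\ell$, such that $X'$ is smooth and projective over a finite extension of $k$ and the preimage $Y$ of $Z$ has simple normal crossings. By Lemma~\ref{pullback} and Convention~\ref{changek} we may replace $X$ by $X'$ and $\xi$ by its pull-back. For the same reason we may extend $k$ by any extension of degree prime to $\ell$. So Bertini's theorem is available also for finite $k$. We add a transversal ample divisor to $Y$ to make $U$ affine.

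\medskip\noindent
\underline{Step 2}. \emph{The case $a=d$.}

\smallskip
If $k$ is finite, then $\xi=0$ by Proposition~\ref{keyfinite}. If $k$ is global, the iterated residues of the cycle $\xi$ vanish, and $\xi=0$ by Proposition~\ref{key}.

\medskip
From now on $a<d$. We choose a transversal ample divisor $H$. If $k$ is global, we take $H=Z_b$ satisfying both Lemma~\ref{lefschetz} and Proposition~\ref{key}. By induction $H_a(H)=0$. So it suffices to represent $\xi$ by a cycle supported on $H$.

For a stratum $S$ and a set $J$ of indices $j$ with $S\not\subset Y_j$, we put
\[
V(S,J)=S\sm\Bigl(H\cup\bigcup_{j\in J}Y_j\Bigr).
\]
This variety is smooth and affine. For a further such index $j$, the complement of $V(S,J\cup\{j\})$ in $V(S,J)$ is the disjoint union of the $V(S',J)$, where $S'$ runs through the components of $S\cap Y_j$. Hence we have exact sequences
\begin{equation}\label{loc}
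H_t(V(S,J))\to H_t(V(S,J\cup\{j\}))\to\bigoplus_{S'}H_{t-1}(V(S',J)).
\end{equation}

\medskip\noindent
\underline{Step 3}. \emph{The case $a<d-1$.}

\smallskip
Let $S\ne X$ be a stratum of dimension $s$. If $s>e$, then $H_t(S\cap H)\to H_t(S)$ is an isomorphism for all $t$. For $t>e$ both sides vanish by induction, and for $t\le e$ we use Proposition~\ref{low} and \eqref{full}. Thus
\begin{equation}\label{vanish}
H_t(S\sm H)=0\quad\text{for all }t,\text{ if }e<s<d.
\end{equation}
If $k$ is finite and $s=1$, then $H_0(S\cap H)\to H_0(S)$ is surjective by Proposition~\ref{low}. So in all cases $H_t(S\sm H)=0$ for $t<s$. By \eqref{loc} and induction on $\#J$, we get $H_t(V(S,J))=0$ for $t<s$.

The variety $Y\sm H$ has a filtration by closed subsets with successive differences $V(Y_j,\{1,\dots,j-1\})$. Hence $H_a(Y\sm H)=0$ for $a<d-1$, and $\xi$ comes from $H_a(Y\cap H)$.

\medskip\noindent
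\underline{Step 4}. \emph{The case $a=d-1$ for global $k$.}

\smallskip
Let $\zeta\in R^i_{d-1}(Y\sm H)$ be a cycle. Iterated residues along a chain of strata $S_{d-1}\supset\dots\supset S_s$, with $\dim S_t=t$, give an element at the generic point of $S_s$. Since $\partial\zeta=0$ and $\partial\partial=0$, descending induction on $s$ shows that on $S_s\sm H$ this element has nonzero residues only along strata. The same relations show that two chains differing in one member other than $S_s$ give opposite elements. So the iterated residue $\rho_x(\zeta)$ at a corner $x$ is independent of the chain up to sign. We fix the sign by using the chain that defines $\res$.

If all $\rho_x(\zeta)$ vanish, then $\zeta=0$. Indeed, suppose that the iterated residues vanish on all strata of dimension $s-1$, where $1\le s\le d-1$. Then an iterated residue on a stratum $S$ of dimension $s$ lies in $H_s(S\sm H)$, which is zero by \eqref{vanish}.

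Now represent $\xi$ by a cycle $z$ on $Y$. By Proposition~\ref{key} there is $\tau\in T_i(N(U\sm H))$ with $\res\tau=(\rho_x(z))_x$. We regard $\tau$ as an element of $R^i_d(X)$. The cycle $z-\partial\tau$ is supported on $Y\cup H$, and all its invariants $\rho_x$ vanish. So it is supported on $H$.

\medskip\noindent
\underline{Step 5}. \emph{The case $a=d-1$ for finite $k$.}

\smallskip
By the Gysin sequence and the affine Lefschetz theorem, the residue map
\begin{equation}\label{gysin}
N(V(S,J\cup\{j\}))\lang\bigoplus_{S'}N(V(S',J))
\end{equation}
is surjective for every stratum $S$, including $S=X$. It remains surjective after applying $T_0$.

We claim that for a stratum $S\ne X$ of dimension $s$ the map
\[
T_0(N(V(S,J)))\lang H_s(V(S,J))
\]
is surjective. For $J=\varnothing$ this is trivial if $s=0$, it follows from the Gysin sequence if $s=1$, and it follows from \eqref{vanish} if $s\ge2$. The general case follows from \eqref{loc} and \eqref{gysin} by induction on $\#J$.

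Suppose that $\xi$ is represented by a cycle $z$ on $H\cup Y_1\cup\dots\cup Y_j$ with $j\ge1$. The component of $z$ at $Y_j$ lies in $H_{d-1}(V(Y_j,\{1,\dots,j-1\}))$. By the claim and \eqref{gysin}, it is the residue of some $\tau\in T_0(N(V(X,\{1,\dots,j\})))$. Then $z-\partial\tau$ is supported on $H\cup Y_1\cup\dots\cup Y_{j-1}$. After $n$ such steps we reach a cycle on $H$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thmA} and \ref{thmB}]
Theorem~\ref{thmB} is the combination of Lemma~\ref{rows}, Proposition~\ref{low} and Theorem~\ref{acyclic}.

Let $k$ be global, and let $I$ be the image of the middle map in Lemma~\ref{rows}. Theorem~\ref{acyclic} for $R^1$ gives $\KH_a(X,\cF)\cong H_a(I)$ for $a\ge2$, and the exact sequence
\[
0\to\KH_1(X,\cF)\to H_1(I)\to H_0(R^1(X))\to\KH_0(X,\cF)\to H_0(I)\to0.
\]
For $R^0$ it gives $H_a(I)\cong\bigoplus_v\KH_a(X_v,\cF)$ for $a\ge1$, and the exact sequence
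\[
0\to H_0(I)\to\bigoplus_v\KH_0(X_v,\cF)\to H_0(R^0(X))\to0.
\]
We splice the two sequences and apply Proposition~\ref{low}.
\end{proof}

\section{Finiteness and norms}

The first application concerns open and singular varieties. It applies in particular to every variety with coefficients in any finite $G_k$-module of order invertible in $k$.

\begin{corollary}
Let $X$ and $\cF$ be as in Theorems \ref{thmA} and \ref{thmB}, and let $Z$ be any variety with a morphism to $X$. If $k$ is finite, the groups $\KH_a(Z,\cF)$ are finite. If $k$ is global, the maps $\KH_a(Z,\cF)\to\bigoplus_v\KH_a(Z_v,\cF)$ have finite kernel and cokernel.
\end{corollary}

\begin{proof}
By Lemma~\ref{rows} it suffices to show that $R^i(Z)$ has finite homology. By induction on $\dim Z$, this property is unchanged when $Z$ is replaced by a dense open subscheme. So we may assume that $Z$ is integral and projective over $X$. Gabber's theorem gives an alteration $Z'\to Z$ of degree prime to $\ell$, with $Z'$ smooth and projective over a finite extension of $k$. The homology of $R^i(Z')$ is finite by Theorem~\ref{acyclic} and Proposition~\ref{low}. Over a dense open $V\subset Z$ the alteration is a finite flat map $V'\to V$, and then $R^i(V)$ is a direct summand of $R^i(V')$.
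\end{proof}

The Hasse norm theorem fails for biquadratic extensions of global fields, but its analogue in higher dimensions holds for all \'etale coverings of invertible degree. This is the only place where we use the norm residue isomorphism \cite{Vo}.

\begin{corollary}[Hasse norm theorem]\label{norms}
Let $\pi:X'\to X$ be a finite \'etale morphism of smooth, projective, connected varieties over $k$, of degree invertible in $k$. Let $L/K$ be the extension of function fields. Put $r=\dim X$ if $k$ is finite and $r=\dim X+1$ if $k$ is global, and assume $r\ge2$. Then $\xi\in K^M_r(K)$ is a norm from $L$ if and only if the following conditions hold.
\begin{enumerate}
\item[\rm(i)] For every $x\in X$ of codimension one, the tame symbol $\partial_x\xi$ is a norm from $\bigoplus_{\pi(y)=x}K^M_{r-1}(k(y))$.
\item[\rm(ii)] If $k$ is global, then for every place $v$ the image of $\xi$ in $K^M_r(K\otimes_kk_v)$ is a norm from $L\otimes_kk_v$.
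\end{enumerate}
\end{corollary}

\begin{proof}
The conditions are clearly necessary. For the converse take $m=\deg\pi$, which need not be a prime power, and define a lisse sheaf $\cF$ by the exact sequence
\[
0\to\cF\to\pi_*\Z/m\Z\xrightarrow{\mathrm{tr}}\Z/m\Z\to0.
\]
We have $K^M_r(K)/m=H^r(K,\Z/m\Z(r))$, likewise for $L$, and all multiples of $m$ are norms. So $\xi$ is a norm if and only if its image $\alpha\in H^{r+1}(K,\cF(r))$ under the connecting map vanishes. Condition (i) says that $\alpha$ lies in $\KH_d(X,\cF)$, where $d=\dim X$. If $k$ is finite, this group is zero by Theorem~\ref{thmB}. If $k$ is global, condition (ii) says that $\lambda_d(\alpha)=0$, and $\lambda_d$ is injective by Theorem~\ref{thmA}.
\end{proof}

\end{document}
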